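\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kB}{\mathfrak{B}}
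\newcommand{\br}{\mathbf{r}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Fontaine-Mazur without finite ramification]{On the Fontaine-Mazur conjecture without finite ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous, semisimple, odd representation of $G_\Q$ into $\GL_2(\Qb)$ which is de Rham at $p$ with distinct Hodge-Tate weights is a uniform limit of cuspidal modular representations with the same weights, determinant and inertial types. The representation may be reducible or ramified at infinitely many primes, and there is no condition on $p$ or on the residual representation. We also show that being a limit of modular representations of arbitrary weights is a local condition at $p$ and $\infty$. Both results are deduced from the finitely ramified case by means of a lifting theorem for representations modulo $p^N$, with an explicit loss of precision that does not depend on the ramification.
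\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Call a representation of $G_\Q$ \textit{modular} if it is isomorphic to a Tate twist of the $p$-adic representation attached to a cuspidal eigenform of weight at least two. The odd regular case of the Fontaine-Mazur conjecture for $\GL_2$ over $\Q$ is now known:

\begin{thm}[\cite{Pan22}, \cite{Zha24}, \cite{OAI26}]\label{FM}
Let $p$ be a prime and let $\rho:G_\Q\to\GL_2(\Qb)$ be continuous. Suppose that
\begin{itemize}
\item $\rho$ is irreducible,
\item $\rho$ is unramified at almost all primes,
\item $\rho|_{G_{\Q_p}}$ is de Rham with distinct Hodge-Tate weights,
\item $\rho$ is odd.
\end{itemize}
Then $\rho$ is modular.
\end{thm}

Building on work of Skinner-Wiles, Kisin, Emerton, Khare-Wintenberger and others, Pan \cite{Pan22} proved this for odd $p$, apart from one local residual type at $p=3$. That case was settled by Zhang \cite[Theorem 1.0.2]{Zha24}. The case $p=2$ is the subject of the preprint \cite{OAI26}; see also \cite{Tho26}.

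The first two hypotheses are global, and the last two are local. The global ones cannot simply be deleted. Indeed, there are infinitely ramified representations satisfying the other three, which were constructed in \cite{Ram00}, \cite{KR03} and \cite{KLR05} by passage to a $p$-adic limit; see also \cite{Kha03}. We prove that the two local hypotheses alone force a semisimple representation to be a limit of modular ones. Here $\rho$ is the \textit{limit} of a sequence $(\rho_n)$ if $\rho_n(g)\to\rho(g)$ uniformly in $g$.

\begin{thm}[Sections \ref{sec irr} and \ref{sec red}]\label{main}
Let $p$ be a prime and let $\rho:G_\Q\to\GL_2(\Qb)$ be continuous and semisimple. Suppose that
\begin{itemize}
\item $\rho|_{G_{\Q_p}}$ is de Rham with distinct Hodge-Tate weights,
\item $\rho$ is odd.
\end{itemize}
Then $\rho$ is a limit of modular representations which have the same determinant as $\rho$, the same Hodge-Tate weights, and the same inertial type at every prime.
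\end{thm}

Both hypotheses are necessary, because the de Rham representations with given weights and inertial type form a closed set \cite{Kis08}. The second does not follow from the first, even for irreducible $\rho$ (Remark \ref{even}). Theorem \ref{FM} tells us exactly when the sequence can be taken to be constant. If the weights are allowed to vary, we obtain a local-global principle.

\begin{thm}[Sections \ref{sec irr} and \ref{sec red}]\label{closure}
A continuous semisimple representation $\rho:G_\Q\to\GL_2(\Qb)$ is a limit of modular representations if and only if it is odd and $\rho|_{G_{\Q_p}}$ is a limit of de Rham representations with distinct Hodge-Tate weights.
\end{thm}

The reduction of $\rho$ modulo $p^N$ is finitely ramified, so the problem is to lift it to a representation to which Theorem \ref{FM} applies. Our deformation-theoretic result does this. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, let $\varepsilon$ be the cyclotomic character, and normalize the valuation by $\val(p)=1$.

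\begin{thm}[Section \ref{sec lift}]\label{lifting}
Let $\delta:G_\Q\to\cO^\times$ be a continuous odd character, and let $\rho_N:G_\Q\to\GL_2(\cO/p^N)$ be continuous. Suppose that
\begin{itemize}
\item for every place $v$, we are given a continuous lift $r_v:G_{\Q_v}\to\GL_2(\cO)$ of $\rho_N|_{G_{\Q_v}}$ with determinant $\delta$, unramified for almost all $v$,
\item $r_p$ is de Rham with distinct Hodge-Tate weights,
\item there is $g\in G_\Q$ such that $\rho_N(g)$ is scalar and $c:=\val(\varepsilon(g)-1)$ satisfies $9c<N$.
\end{itemize}
Then, after enlarging $\cO$, there is a continuous, absolutely irreducible, finitely ramified $\rho':G_\Q\to\GL_2(\cO)$ with determinant $\delta$ such that
\[\rho'\equiv\rho_N \pmod{p^{N-5c}},\]
$\rho'$ is de Rham at $p$ with the Hodge-Tate weights of $r_p$, and $\rho'$ has the inertial type of $r_v$ at every prime $v$.
\end{thm}

\begin{rem}
Theorem \ref{FM} is an input to this paper and is not reproved. It is used only to conclude that the lift $\rho'$ is modular. In particular, Theorems \ref{main} and \ref{closure} depend on \cite{OAI26} when $p=2$. Theorem \ref{lifting} uses no automorphy result.
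\end{rem}

Lifting by means of auxiliary primes goes back to Ramakrishna \cite{Ram02}. The results closest to Theorem \ref{lifting} are those of Khare-Ramakrishna \cite{KR15} and Camporino-Pacetti \cite{CP18}, which lift representations modulo $p^N$ with large image, and those of Hamblen-Ramakrishna \cite{HR08} and Fakhruddin-Khare-Patrikis \cite{FKP21,FKP22}, which allow small or reducible residual image under hypotheses on $p$ and on the adjoint representation. Dotto-Thorne \cite{DT26} adapt the latter method to reductions of a finitely ramified ordinary representation. We follow the two-stage plan of \cite{FKP21}: first lift to high finite precision, then pass to the limit with a fixed ramification set. There are three difficulties in our situation.

\begin{itemize}
\item \textbf{Deeply ramified primes.} For every $N$, there may be primes at which $\rho$ is ramified modulo $p^N$ but trivial modulo $p^{N-1}$. These local representations are as close to a singular point of the local lifting space as the precision allows, so increasing $N$ does not make Hensel's lemma applicable.
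\item \textbf{The adjoint representation.} The doubling method of \cite{KLR05,FKP21} uses the independence of the fields cut out by classes in the adjoint representation and by classes in its Tate dual. This can fail for a general residual representation, notably when $p=2$.
\item \textbf{Reducible representations.} For $\rho=1\oplus\varepsilon^{k-1}$ with $k\geq2$ and large $N$, the element $g$ of Theorem \ref{lifting} need not exist.
\end{itemize}

The proof has three corresponding ingredients.

1) \textbf{A gap in the depths of ramification.} One lifting step gains almost $m$ digits, where $m$ is as large as we like, and all the new ramification appears at the bottom of this range (Proposition \ref{step}). Afterwards every local condition is linear to high accuracy. The Selmer groups are then controlled up to constants depending only on the image, an approach also taken in \cite{Tho26}.

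2) \textbf{Corestricted Kummer classes.} We correct a cohomology class at its auxiliary primes by corestricting Kummer classes from the full splitting field (Proposition \ref{linear}). This uses the pigeonhole argument from the proof of Shafarevich's theorem on solvable Galois groups \cite[Chapter IX]{NSW08}, in which the reciprocity law takes the place of independence.

3) \textbf{Passage through a non-split extension.} A sum of two characters is a limit of non-split extensions. For a suitable extension the loss in each lifting step is bounded, which lets us create the element $g$ (Proposition \ref{Borel}).

\begin{rem}[The level]
The approximating eigenforms may be special at auxiliary primes where $\rho$ is unramified. This is unavoidable for reducible $\rho$, since only finitely many newforms have given weight, inertial types and finite ramification set. We do not know whether auxiliary primes can be avoided when $\rho$ is irreducible and infinitely ramified.
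\end{rem}

Section \ref{sec def} collects the duality statements and the local results. Section \ref{sec step} constructs lifts of finite precision with prescribed local components, and Section \ref{sec lift} proves Theorem \ref{lifting}. Theorems \ref{main} and \ref{closure} are proved for irreducible $\rho$ in Section \ref{sec irr} and for reducible $\rho$ in Section \ref{sec red}.

\subsection{Notations}
Let $E$ be the fraction field of $\cO$ and $\varpi$ a uniformizer. All representations and cochains are continuous. We write $G_v\subset G_\Q$ for a decomposition group and $\Frob_v$ for an arithmetic Frobenius element. When an auxiliary prime is chosen, its decomposition group is chosen with it. The \textit{inertial type} of a local representation is the restriction to inertia of its Weil-Deligne representation, forgetting the monodromy operator.

Put $\kg=\mathfrak{sl}_2(\cO)$ and $\Gamma_a=\ker(\SL_2(\cO)\to\SL_2(\cO/p^a))$. For $a\ge m$, the map $X\mapsto1+p^aX$ identifies $\kg/p^m$ with $\Gamma_a/\Gamma_{a+m}$. For $a\ge2$ the group $\Gamma_a$ is uniform: its $p^k$-th powers form $\Gamma_{a+k}$, and its Frattini subgroup is $\Gamma_{a+1}$. The nilpotent matrices
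\[Y_+=\mat0100,\qquad Y_-=\mat0010,\qquad Y_0=\mat1{-1}1{-1}\]
form an $\cO$-basis of $\kg$. Multiplying them by a $\Z_p$-basis of $\cO$ consisting of units, we obtain a $\Z_p$-basis $\kB$ of $\kg$. Every element of $\kB$ is $\GL_2(\cO)$-conjugate to $Y_+$.

A character $G_\Q\to\cO^\times$ is finitely ramified, since inertia away from $p$ has finite image and $1+p^2\cO$ is torsion free. In Sections \ref{sec def}--\ref{sec lift} we fix such a character $\delta$, and \textit{all two-dimensional representations have determinant $\delta$}.

\section{Galois deformation theory}\label{sec def}
This section recalls the cohomological tools and describes the local lifting spaces. For the auxiliary primes, we need to know the scale at which these spaces become linear.

\subsection{Obstructions and duality}
Let $G$ be a local or global Galois group, let $\rho:G\to\GL_2(\cO/p^a)$, and let $m\le a$. Put $V=\kg/p^m$ with the adjoint action. The obstruction to lifting $\rho$ to $\cO/p^{a+m}$ is a class $o\in H^2(G,V)$. If $\rho'$ is one lift, the others are $(1+p^az)\rho'$ with $z\in Z^1(G,V)$, and coboundaries correspond to conjugation by $\Gamma_a$. If $a-k\ge m$, computing with the same set-theoretic lift shows:
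\begin{itemize}
\item[(O)] The obstruction to lifting $\rho\bmod p^{a-k}$ to $\cO/p^{a-k+m}$ is $p^ko$.
\end{itemize}

Let $M$ be a finite $G_\Q$-module of $p$-power order, and put $M^*=\Hom(M,\mu_{p^\infty})$. Let $S$ be a finite set of places containing $p$, $\infty$ and the primes where $M$ ramifies. Subgroups $L_v\subset H^1(G_v,M)$ for $v\in S$ define a Selmer group $\Sel\subset H^1(G_{\Q,S},M)$, and their annihilators define $\Sel^*\subset H^1(G_{\Q,S},M^*)$. Write $\ker^i$ for the locally trivial classes in $H^i$, taking all places for $G_\Q$ and the places of $S$ for $G_{\Q,S}$. We use the following facts \cite[8.6.7, 8.6.10, 8.7.9]{NSW08}.
\begin{itemize}
\item[(D1)] For $G=G_\Q$ or $G_{\Q,S}$, the groups $\ker^2(G,M)$ and $\ker^1(G,M^*)$ are dual.
\item[(D2)] An element $(z_v)$ of $\bigoplus_{v\in S}H^1(G_v,M)/L_v$ comes from $H^1(G_{\Q,S},M)$ if and only if $\sum_v\langle z_v,\psi\rangle_v=0$ for all $\psi\in\Sel^*$.
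\item[(D3)] $\displaystyle\frac{|\Sel|}{|\Sel^*|}=\frac{|H^0(G_\Q,M)|}{|H^0(G_\Q,M^*)|}\prod_{v\in S}\frac{|L_v|}{|H^0(G_v,M)|}.$
\end{itemize}
We also use Sah's lemma: if $g$ is central in a group $G$, then $g-1$ kills $H^1(G,M)$.

\begin{lem}\label{Lazard}
Let a compact $p$-adic Lie group $\cG$ act on a finite free $\Z_p$-module $W$. If $H^i(\Lie\cG,W[1/p])=0$ for $i=0,1$, then the orders of $H^0(\cG,W/p^m)$ and $H^1(\cG,W/p^m)$ are bounded independently of $m$.
\end{lem}
\begin{proof}
By \cite{Laz65}, each $H^i(\cG,W)$ is finitely generated, and $H^i(\cG,W)[1/p]$ embeds in $H^i(\Lie\cG,W[1/p])$. Now use the long exact sequence for multiplication by $p^m$.
\end{proof}

\subsection{Local lifting spaces}
Put $d_\infty=2$, $d_p=4$, and $d_v=3$ for all other places. Write $\cO\langle\xi\rangle$ for the $p$-adic completion of $\cO[\xi_1,\dots,\xi_{d_v}]$.

\begin{defn}
Let $r:G_v\to\GL_2(\cO)$ and $s\ge1$. A \textit{chart of depth $s$} at $r$ is a representation $\br:G_v\to\GL_2(\cO\langle\xi\rangle)$ such that
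\begin{enumerate}
\item $\br(0)=r$ and $\br\equiv r\pmod{p^s}$;
\item the cocycles $z_i=p^{-s}\frac{\partial\br}{\partial\xi_i}(0)\,r^{-1}\in Z^1(G_v,\kg)$, $1\le i\le d_v$, are linearly independent modulo $\varpi$, and their $E$-span contains the coboundaries;
\item if $v$ is finite, every $\br(\xi)$ with $\xi\in\cO^{d_v}$ has the inertial type of $r$; if $v=p$, every such $\br(\xi)$ is de Rham with the Hodge-Tate weights of $r$.
\end{enumerate}
\end{defn}

Conjugation by $\GL_2(\cO)$ takes charts to charts of the same depth. The next lemma is a form of the local construction in \cite[Section 4]{FKP21}.

\begin{lem}\label{linearize}
Let $\br$ be a chart of depth $s$ at $r$, let $n\ge s+m$, and put $V=\kg/p^m$. Let $Z_v\subset Z^1(G_v,V)$ be the $\cO$-span of the reductions of the $z_i$. Let $\cD_v$ be the compact set of $\Gamma_n$-conjugates of the $\br(\xi)$ with $\xi\in p^{n-s}\cO^{d_v}$.

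1) $Z_v$ is free of rank $d_v$ over $\cO/p^m$ and contains the coboundaries.

2) If $r'\in\cD_v$, $z\in Z_v$ and $j\ge n$, then $(1+p^jz)r'\bmod p^{j+m}$ is the reduction of a member of $\cD_v$.
\end{lem}
\begin{proof}
Independence modulo $\varpi$ gives the freeness. It also shows that the $\cO$-span of the $z_i$ is saturated in $Z^1(G_v,\kg)$, so this span contains the coboundaries. This proves 1).

For 2), write $\br=r+p^sP$, where $P$ has integral coefficients and $P(0)=0$. For $\xi\in p^{n-s}\cO^{d_v}$ and $\eta\in\cO^{d_v}$, Taylor's formula and the inequality $n-s\ge m$ give
\[\br(\xi+p^{j-s}\eta)\equiv\Big(1+p^j\sum_i\eta_iz_i\Big)\br(\xi)\pmod{p^{j+m}}.\]
Since $\Gamma_n$ acts trivially on $V$, we may conjugate this congruence by $\Gamma_n$.
\end{proof}

\begin{prop}\label{charts exist}
Let $r:G_v\to\GL_2(\cO)$. Assume that $r$ is odd if $v=\infty$, and de Rham with distinct Hodge-Tate weights if $v=p$. After enlarging $\cO$, there is a chart at $r$.
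\end{prop}
\begin{proof}
For finite $v$, let $R$ be the framed deformation ring with determinant $\delta$ and the inertial type of $r$; if $v=p$, take the potentially semistable ring with the weights of $r$. By \cite[Section 3]{Kis08} and \cite[Section 3]{BG19}, the ring $R[1/p]$ is equidimensional of dimension $d_v$, and it is regular at $r$ if $\Hom(\mathrm{WD}(r),\mathrm{WD}(r)(1))=0$. Moreover, the quotient of $R$ on which the monodromy operator vanishes has regular generic fibre of dimension $d_v$.

If $r$ has non-zero monodromy, then $\mathrm{WD}(r)$ is a twist of the special representation and the $\Hom$ group vanishes. Otherwise we replace $R$ by the quotient just described. For $v=\infty$ we take the whole framed deformation ring with determinant $\delta$. Its generic fibre is regular of dimension $2$, since $H^i(G_\infty,\kg[1/p])=0$ for $i>0$.

In each case, $r$ has a polydisc neighbourhood of dimension $d_v$ in the rigid generic fibre of $R$. The tangent space $T\subset Z^1(G_v,\kg[1/p])$ contains the coboundaries, because the conditions imposed are invariant under conjugation. Choose coordinates $x_i$ centred at $r$ whose tangent vectors form a basis of $T\cap Z^1(G_v,\kg)$. The universal lift is bounded by $1$ on some polydisc $\val(x_i)\ge A$ with $A\geq0$, so its Taylor coefficients of degree $k$ have valuation at least $-Ak$. Substituting $x=p^s\xi$ with $s>2A$ gives a chart of depth $s$.
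\end{proof}

For a prime $w\ne p$, the group $G_w$ has the quotient $\Z_p\rtimes\widehat\Z$. It is generated by an inertia element $\tau_w$ and by $\Frob_w$, with $\Frob_w\tau_w\Frob_w^{-1}=\tau_w^w$.

\begin{lem}\label{explicit}
Let $w\ne p$ be a prime at which $\delta$ is unramified.

1) An unramified $r:G_w\to\GL_2(\cO)$ has a chart of depth $1$ for which $Z_w$ is the group of all unramified cocycles.

2) Let $s\geq1$, and define $r$ by
\[r(\Frob_w)=\lambda\mat wx01,\qquad r(\tau_w)=\mat1y01,\qquad\lambda^2w=\delta(\Frob_w).\]
Suppose that $w-1,x,y\in p^s\cO$, and that $w-1$ or $y$ has valuation exactly $s$. Then $r$ has a chart of depth $s$. If $x=y=0$, then $Z_w$ is spanned by the unramified cocycles sending $\Frob_w$ to $Y_+$ and to $Y_-$, together with the cocycle $z_3$ given by $\Frob_w\mapsto0$, $\tau_w\mapsto Y_+$.
\end{lem}
\begin{proof}
For 1), multiply $r(\Frob_w)$ on the left by $(1+p\xi_1Y_+)(1+p\xi_2Y_-)(1+p\xi_3Y_0)$.

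For 2), replace $(x,y)$ by $(x+p^s\xi_2,y+p^s\xi_3)$ and conjugate by $1+\xi_1Y_-$. Since $r$ is scalar modulo $p^s$, this family is congruent to $r$ modulo $p^s$. All its members have trivial inertial type. Put $H=\diag(1,-1)$. Modulo $\varpi$, the values of $z_1,z_2,z_3$ on $(\Frob_w,\tau_w)$ are
\[\Big(\frac{w-1}{p^s}Y_--\frac x{p^s}H,\ -\frac y{p^s}H\Big),\qquad(Y_+,0),\qquad(0,Y_+),\]
and these are linearly independent. The coboundary of $Y_-$ is a multiple of $z_1$. Conjugation by an upper triangular matrix changes only $x$ and $y$, so the remaining coboundaries lie in the span of $z_2,z_3$. If $x=y=0$, then $z_1$ is unramified and $z_1(\Frob_w)=p^{-s}(1-w^{-1})Y_-$, which gives the last assertion.
\end{proof}

\section{Lifting with prescribed local components}\label{sec step}
In this section we increase the precision of a global representation while prescribing its local components exactly. Neither oddness nor the de Rham condition is used.

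\subsection{Kummer classes}
Put $q=p^m$, and let $K/\Q$ be a finite Galois extension containing $\mu_{2q}$. In particular, $K$ is totally imaginary.

\begin{lem}\label{Kummer}
Let $\Sigma$ be a finite set of primes containing $p$ and the primes ramified in $K$. For $1\le i\le d$ and each place $\mathfrak v$ of $K$ above $\Sigma$, let $y_{i,\mathfrak v}$ be a unit of $K_{\mathfrak v}$, equal to $1$ if $\mathfrak v\mid p$. Then there are elements $x_1,\dots,x_d\in K^\times$ and a set $Q$ of $2d$ primes outside $\Sigma$, all split completely in $K$, such that
\begin{enumerate}
\item $(x_i)=\mathfrak w_i\mathfrak w_i'$, where the $2d$ primes $\mathfrak w_i,\mathfrak w_i'$ lie above the distinct members of $Q$;
\item $x_i\in y_{i,\mathfrak v}^2K_{\mathfrak v}^{\times q}$ for all $\mathfrak v$ above $\Sigma$;
\item $x_i$ is a $q$-th power at every place above $Q$ other than $\mathfrak w_i$ and $\mathfrak w_i'$.
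\end{enumerate}
\end{lem}
\begin{proof}
Write $(a/b)$ for the $q$-th power residue symbol. For $g\in\Gal(K/\Q)$ we have $g(a/b)=(ga/gb)$. If $a,b$ are coprime, prime to $p$, and $q$-th powers at all places above $p$, the reciprocity law gives $(a/b)=(b/a)$.

Suppose first that $d=1$. Every ray class contains infinitely many primes of degree one. We can therefore choose successively $\pi_1,\pi_2,\ldots\in K^\times$, generating prime ideals above distinct completely split primes outside $\Sigma$, such that
\[\pi_j\in y_{1,\mathfrak v}K_{\mathfrak v}^{\times q}\quad(\mathfrak v\text{ above }\Sigma),\qquad
\pi_j\pi_k\equiv1\pmod{g\pi_k}\quad(k<j,\ g\ne1).\]
There are finitely many possibilities for the function $s_j(g)=(\pi_j/g\pi_j)$ of $g\ne1$. Choose $k<j$ with $s_k=s_j=:s$, and put $x_1=\pi_k\pi_j$. For $g\neq1$ we have $(x_1/g\pi_k)=1$ by construction. Moreover,
\begin{align*}
(\pi_k/g\pi_j)&=(g\pi_j/\pi_k)=g(\pi_j/g^{-1}\pi_k)\\
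&=g(\pi_k/g^{-1}\pi_k)^{-1}=(g\pi_k/\pi_k)^{-1}=s(g)^{-1}.
\end{align*}
Hence $(x_1/g\pi_j)=1$ as well.

In general, construct $x_1,\dots,x_d$ in turn. When constructing $x_i$, add the primes already used to $\Sigma$, with $y_{i,\mathfrak v}=1$ above them. Then each of the two prime factors $\pi$ of $x_i$ is a $q$-th power at every place above those primes. For $i'<i$ and every $g$, it follows that $(x_{i'}/g\pi)=(g\pi/x_{i'})=1$. This proves (3).
\end{proof}

\begin{prop}\label{linear}
Let $G_\Q$ act on $V=\kg/p^m$ through $\Gal(K/\Q)$, and suppose that $p^e$ kills $H^1(\Gal(K/\Q),V^*)$. Let $S$ be a finite set of places containing $p$, $\infty$ and the primes ramified in $K$, and let $z_v\in H^1(G_v,V)$ for $v\in S$. Then there are a finite set $Q$ of primes outside $S$, split completely in $K$, and a class $h\in H^1(G_{\Q,S\cup Q},V)$ such that
\begin{enumerate}
\item $h|_{G_v}=2p^ez_v$ for $v\in S$;
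\item for $w\in Q$, the homomorphism $h|_{G_w}$ is $\kappa_wY_w$ or $2\kappa_wY_w$, where $Y_w\in\kB$ and $\kappa_w:G_w\to\Z/q$ is surjective on inertia.
\end{enumerate}
\end{prop}
\begin{proof}
Fix an isomorphism $\mu_q\cong\Z/q$ over $K$, and regard the local pairings as $\Z/q$-valued. On the finite group $H^1(G_{\Q,S},V^*)$, consider the characters
\[\psi\mapsto\psi(\sigma)(Y),\qquad\sigma\in G_K,\ Y\in\kB.\]
Their common kernel is $H^1(\Gal(K/\Q),V^*)$. The character $-\sum_{v\in S}\langle p^ez_v,\cdot\rangle_v$ vanishes on this kernel, so it is a finite sum of such characters, with repetitions allowed. By the Chebotarev density theorem, we can write it as
\[\psi\mapsto\sum_{t\in T}\psi(\Frob_t)(Y_t),\]
where $Y_t\in\kB$ and $T$ is a finite set of primes outside $S$ which split completely in $K$.

By local duality, there is $\kappa_t:G_t\to\Z/q$, surjective on inertia, such that $\langle\kappa_tY_t,\psi\rangle_t=\psi(\Frob_t)(Y_t)$ for unramified $\psi$. Apply (D2) with the zero condition on $S$ and the unramified condition on $T$. The dual Selmer group is $H^1(G_{\Q,S},V^*)$. Hence there is $h_0\in H^1(G_{\Q,S\cup T},V)$ such that $h_0|_{G_v}=p^ez_v$ for $v\in S$, and $h_0|_{G_t}-\kappa_tY_t$ is unramified for $t\in T$.

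Write $\kappa(x)$ for the $\Z/q$-valued Kummer character of $x$. Let $\mathfrak t$ be the place of $K$ determined by $G_t$. The unramified characters of $G_t$ with values in $\Z/q$ are the Kummer characters of units, so
\[h_0|_{G_t}=\kappa_tY_t+\sum_{Y\in\kB}\kappa(y_{Y,\mathfrak t})Y\]
for some units $y_{Y,\mathfrak t}$ of $K_{\mathfrak t}$. Put $y_{Y,\mathfrak v}=1$ at all other finite places above $S\cup T$. Lemma \ref{Kummer} gives elements $(x_Y)_{Y\in\kB}$ and a set of primes $Q'$. Define
\[h=2h_0-\sum_{Y\in\kB}\operatorname{cores}_{K/\Q}(\kappa(x_Y)Y),\qquad Q=T\cup Q'.\]
The localization of a corestriction at $v$ is a sum over the places of $K$ above $v$, and a place where $x_Y$ is a $q$-th power contributes zero. Thus $h=2p^ez_v$ at $v\in S$, and $h=2\kappa_tY_t$ at $t\in T$. At $w\in Q'$, exactly one $Y$ and one place contribute, and $x_Y$ is a uniformizer at that place. For the corresponding choice of $G_w$ we get $h|_{G_w}=-\kappa(x_Y)Y$. At all other primes $h$ is unramified.
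\end{proof}

\subsection{The lifting step}

\begin{defn}
A \textit{datum of level $N$} consists of a representation $\rho:G_\Q\to\GL_2(\cO/p^N)$, a finite set of places $S$ containing $p$, $\infty$ and the primes where $\rho$ or $\delta$ ramifies, and lifts $r_v:G_v\to\GL_2(\cO)$ of $\rho|_{G_v}$ for $v\in S$.
\end{defn}

We can always enlarge $S$ by choosing unramified lifts at the new primes.

\begin{prop}\label{step}
Let $(\rho,S,(r_v))$ be a datum of level $N\ge m+4e$, where $m\ge1$ and $e\ge\val(2)$. Put $V=\kg/p^m$. Let $K_0/\Q$ be a finite Galois extension which trivializes $\rho$ and the reductions of $\delta$ and $\varepsilon$ modulo $2p^{N+m}$. Assume that $p^e$ kills
\begin{enumerate}
\item[(a)] $H^1(\Gal(K_0/\Q),V^*)$, and
\item[(b)] $\Hom_{G_\Q}(A,V^*)$ for every $G_\Q$-stable subgroup $A\subset V$.
\end{enumerate}
Then there is a datum $(\rho^+,S\cup Q,(r_v^+))$ of level $N-4e+m$ such that
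\begin{enumerate}
\item $\rho^+\equiv\rho\pmod{p^{N-4e}}$;
\item for $v\in S$, $r_v^+$ is a $\Gamma_{N-4e}$-conjugate of $r_v$;
\item for $w\in Q$, $r_w^+$ has trivial inertial type and a chart of depth at most $N$.
\end{enumerate}
\end{prop}
\begin{proof}
The obstruction to lifting $\rho$ to $\cO/p^{N+m}$ lies in $\ker^2(G_\Q,V)$. By the Chebotarev density theorem, $\ker^1(G_\Q,V^*)$ is contained in $H^1(\Gal(K_0/\Q),V^*)$. So by (a), (D1) and (O), the representation $\rho\bmod p^{N-e}$ has a lift $\rho'$ to $\cO/p^{N-e+m}$.

Let $K$ be the extension of $K_0$ cut out by $\rho'$. Then $\Gal(K/K_0)$ is a $G_\Q$-stable subgroup of $V$. By (a), (b) and inflation-restriction, $p^{2e}$ kills $H^1(\Gal(K/\Q),V^*)$. Let $S'$ be the union of $S$ and the primes ramified in $K$, and choose unramified lifts $r_v$ of $\rho|_{G_v}$ for $v\in S'\setminus S$. For $v\in S'$, write
\[r_v\equiv(1+p^{N-e}z_v)\rho'\pmod{p^{N-e+m}},\qquad z_v\in Z^1(G_v,V).\]
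Apply Proposition \ref{linear} to the classes $(p^e/2)z_v$. We get a set $Q$ and a cocycle $h$ which is cohomologous to $p^{3e}z_v$ at each $v\in S'$. Put $a=N-4e$ and
\[\rho^+=(1+p^ah)\rho'\bmod p^{a+m}.\]
At $v\in S'$ this is the reduction of a $\Gamma_a$-conjugate of $r_v$. In particular, it is unramified on $S'\setminus S$. This gives (1) and (2).

Let $w\in Q$. As $w$ splits in $K$, the representation $\rho'|_{G_w}$ is trivial, and $w\equiv\delta(\Frob_w)\equiv1\pmod{2p^{a+m}}$. Choose a basis in which $Y_w=Y_+$. Then $\rho^+$ sends $\Frob_w$ and $\tau_w$ to the reductions of $\mat1x01$ and $\mat1y01$, where $x\in p^s\cO$, $y\in p^s\cO^\times$, and $s$ is $a$ or $a+\val(2)$. Choose $\lambda\equiv1\pmod{p^{a+m}}$ with $\lambda^2w=\delta(\Frob_w)$. The representation in Lemma \ref{explicit}(2) lifts $\rho^+|_{G_w}$ and has a chart of depth $s\le N$.
\end{proof}

\begin{rem}\label{central}
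Suppose that $\rho(g)$ is scalar and $\val(\varepsilon(g)-1)=c$. Then $c\ge\val(2)$. Take $K_0$ as small as possible. The element $g$ is central in $\Gal(K_0/\Q)$, acts trivially on $V$, and acts on $V^*$ by $\varepsilon(g)$. So (a) and (b) hold with $e=c$, the former by Sah's lemma.
\end{rem}

\section{Finitely ramified lifts}\label{sec lift}
This section proves Theorem \ref{lifting}. Subsection \ref{prep} makes the image large and separates the level from the depths of the charts. Subsection \ref{aux} bounds the exponent of the dual Selmer group, and Subsection \ref{limit} passes to the limit.

\subsection{Preparation}\label{prep}
Keep the hypotheses of Theorem \ref{lifting}. Let $S_0$ consist of $p$, $\infty$ and the primes where $r_v$ is ramified. Enlarge $\cO$ so that Proposition \ref{charts exist} gives a chart at $r_v$ for every $v\in S_0$.

Choose distinct primes $v_0$ and $v_Y$ ($Y\in\kB$) outside $S_0$ such that $\rho_N(\Frob_{v_0})$ is scalar, $\val(v_0-1)=c$, and $\rho_N(\Frob_{v_Y})=1$. At each of these primes $v$, the unit $\delta(\Frob_v)$ has a square root $\lambda_v$ congruent to $\rho_N(\Frob_v)$ modulo $p^{N-c}$. (If $p=2$, note that $c\ge1$ and $N\ge10$.) At these primes we use the unramified lifts
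\[r_{v_0}(\Frob_{v_0})=\lambda_{v_0},\qquad r_{v_Y}(\Frob_{v_Y})=\lambda_{v_Y}(1+p^{N+1}Y).\]
Together with the $r_v$ for $v\in S_0$, they define a datum of level $N-c>8c$.

Let $G_\Q'$ be the closed commutator subgroup of $G_\Q$. Fix $b\ge2$ such that $\Gamma_b$ lies in the closed commutator subgroup of $\Gamma_{N+1}$, and put
\[u=v_0^{(p-1)p^b}\in1+p^b\Z_p,\qquad s_0=\val(u^2-1)\geq b.\]

\begin{lem}\label{gap}
For every $m\ge1$, there are $n\ge m+s_0$ and a datum $(\rho_1,S,(r_v))$ of level $n+m$ such that
\begin{enumerate}
\item $\rho_1\equiv\rho_N\pmod{p^{N-5c}}$;
\item $S\supset S_0$, the $r_v$ with $v\in S_0$ are conjugate to the given ones, and the others have trivial inertial type;
\item every $r_v$ has a chart of depth at most $n-m$;
\item $\rho_1(\Frob_{v_0})=\lambda_{v_0}$, and $\rho_1(G_\Q')$ contains the image of $\Gamma_b$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Proposition \ref{step} repeatedly to the datum above, with $e=c$ and with $4c+1$ in place of $m$. This is allowed by Remark \ref{central}, since $r_{v_0}$ remains scalar. Each step raises the level by one. Stop at a level $N'$ which exceeds $s_0$, $2m+8c$ and the depths of the initial charts. Apply the proposition once more, with $2m+4c$ in place of $m$. The new level is $N'+2m$, and every chart has depth at most $N'$. Put $n=N'+m$.

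Only the last assertion remains. The element $\lambda_{v_Y}^{-1}\rho_1(\Frob_{v_Y})$ is the reduction of a $\Gamma_1$-conjugate of $1+p^{N+1}Y$. These conjugates generate $\Gamma_{N+1}/\Gamma_{N+2}$, hence they generate $\Gamma_{N+1}$ topologically. Taking commutators removes the scalars.
\end{proof}

\begin{rem}\label{even}
If we iterate Proposition \ref{step} forever, we obtain in the limit an absolutely irreducible representation whose restriction to $G_p$ is conjugate to $r_p$. This does not use oddness. Take $\delta=1$, $N=10$, $c=1$, $\rho_N$ trivial, $r_v$ trivial for $v\ne p$, and $r_p=\varepsilon^k\oplus\varepsilon^{-k}$ with $k=(p-1)p^{10}$. For every $p$, we get an \textit{even} irreducible representation which is de Rham with distinct Hodge-Tate weights. See \cite{KR03} for earlier even infinitely ramified representations, and \cite{Cal12} for non-existence results in the finitely ramified case.
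\end{rem}

\subsection{Auxiliary primes}\label{aux}
Let $m$ be even, and fix a datum as in Lemma \ref{gap}. Put $V=\kg/p^m$. Let $K$ be the field cut out by $\rho_1$ and by $\delta,\varepsilon$ modulo $2p^{n+m}$.

Choose $\gamma\in G_\Q'$ with $\rho_1(\gamma)=\diag(u,u^{-1})$, and put $\sigma=\Frob_{v_0}^{2(p-1)p^b}\gamma$. Then
\[\varepsilon(\sigma)=u^2,\qquad\rho_1(\sigma)=\mu\diag(u^2,1),\qquad\mu^2u^2=\delta(\sigma)\]
for some $\mu\in\cO^\times$. Call a prime $w\notin S$ \textit{good} if $\Frob_w=\sigma$ in $\Gal(K/\Q)$. In that case $\val(w-1)=s_0$, and $\delta(\Frob_w)/w$ has a square root congruent to $\mu$ modulo $p^{n+m}$. So $\rho_1|_{G_w}$ has a lift $r_w$ as in Lemma \ref{explicit}(2), with $x=y=0$ and with a chart of depth $s_0\le n-m$.

For $v\in S$ and for good $v$, let $Z_v$ and $\cD_v$ be as in Lemma \ref{linearize}, and let $L_v\subset H^1(G_v,V)$ be the image of $Z_v$. For a finite set $Q$ of good primes, the $L_v$ with $v\in S\cup Q$ define $\cO$-modules $\Sel_Q$ and $\Sel_Q^*$.

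\begin{prop}\label{Selmer}
There is a constant $C$, depending only on $\cO$ and $b$, such that $p^{m/2+C}\Sel_Q^*=0$ for some finite set $Q$ of good primes.
\end{prop}
\begin{proof}
All constants below, including those implied by $\ll$, depend only on $\cO$ and $b$. Choose $Q$ for which $|\Sel_Q^*|$ is minimal.

\textbf{Step 1}. \textit{Bounds coming from the image.}

The group $\Gal(K/\Q)$ contains $\Gamma_b/\Gamma_{n+m}$ as a normal subgroup acting trivially on $\mu_{p^m}$. By Whitehead's lemma, Lemma \ref{Lazard} applies to $\Gamma_b$ acting on $\kg$ and on its dual. Put $V_j=\kg/p^j$ for $j\le m$. We find that $H^0(G_\Q,V_j)$ and $H^0(G_\Q,V_j^*)$ have bounded order. By inflation-restriction, $H^1(\Gal(K/\Q),V)$ and $H^1(\Gal(K/\Q),V^*)$ have bounded exponent. By Burnside's theorem, the $\cO$-span of $\Ad(\Gamma_b)$ has finite index in $\End_\cO(\kg)$.

Let $\alpha:V\to\cO/p^m$ be the upper left entry. For cocycles $\phi$ and $\psi$ with values in $V$ and $V^*$, the groups $\phi(G_K)$ and $\psi(G_K)$ are $\Gamma_b$-stable. Hence there is a constant $C_1$ with the following two properties, for all $k\geq0$.
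\begin{itemize}
\item If $p^k\alpha(\phi(\tau))=0$ for all $\tau\in G_K$, then $p^{k+C_1}$ kills the class of $\phi$.
\item If $p^k\psi(\tau)|_{\cO Y_+}=0$ for all $\tau\in G_K$, then $p^{k+C_1}$ kills the class of $\psi$.
\end{itemize}

\textbf{Step 2}. \textit{One of $\Sel_Q$ and $\Sel_Q^*$ is killed by $p^j$, where $j=m/2+C_1+1$.}

Otherwise, choose $\phi\in\Sel_Q$ and $\psi\in\Sel_Q^*$ not killed by $p^j$. By Step 1, each of the homomorphisms
\[\tau\mapsto p^{m/2}\alpha(\phi(\tau)),\qquad\tau\mapsto p^{m/2}\psi(\tau)|_{\cO Y_+}\]
on $G_K$ has kernel of index at least $p^2\ge4$. Two cosets of these kernels cannot cover $G_K$. Since $\phi(\tau\sigma)=\phi(\tau)+\phi(\sigma)$, and likewise for $\psi$, the Chebotarev density theorem gives a good prime $w\notin Q$ such that neither $\alpha(\phi(\Frob_w))$ nor $\psi(\Frob_w)|_{\cO Y_+}$ is killed by $p^{m/2}$.

Let $U\subset H^1(G_w,V)$ be the unramified subgroup. By Lemma \ref{explicit}(2), $L_w\cap U$ is the kernel of the surjection $U\to\cO/p^m$, $z\mapsto\alpha(z(\Frob_w))$, and $L_w=(L_w\cap U)+\cO z_3$. Let $I_1\subset\cO/p^m$ be the image of $\Sel_Q$ under this surjection. Let $\Psi\supset\Sel_Q^*$ be the dual Selmer group obtained by imposing $L_w\cap U$ at $w$. Comparing two instances of (D3) gives
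\[|\Psi|=|\Sel_Q^*|\cdot|\cO/p^m|/|I_1|.\]

The group $\Sel^*_{Q\cup\{w\}}$ is the kernel of the map from $\Psi$ to the Pontryagin dual of $\cO/p^m$ given by pairing with the multiples of $z_3$. Let $I_2$ be the image of this map. The cocycle $z_3$ takes values in $(\cO/p^m)Y_+\cong(\cO/p^m)(1)$. There it is a unit multiple of the Kummer class of a uniformizer, up to an unramified class. So the image of $\psi$ in $I_2$ is $\psi(\Frob_w)|_{\cO Y_+}$, up to a unit.

Thus $I_1$ and $I_2$ are cyclic $\cO$-modules, and neither is killed by $p^{m/2}$. Therefore $|I_1||I_2|>|\cO/p^m|$, and $|\Sel^*_{Q\cup\{w\}}|<|\Sel_Q^*|$. This contradicts the choice of $Q$.

\textbf{Step 3}. \textit{Comparison of the two Selmer groups.}

We may assume that $j<m$ and $p^j\Sel_Q=0$. For $i\le m$, let $\Sel(i)$ be the Selmer group of $V_i$ defined by the $Z_v\bmod p^i$, and let $\Sel^*(i)$ be the dual Selmer group. As $Z_v$ contains the coboundaries, the factor at $v$ in (D3) is $|\cO/p^i|^{d_v-3}$. The factors at $p$ and $\infty$ cancel, and all the others equal $1$. By Step 1, the ratio $|\Sel(i)|/|\Sel^*(i)|$ is bounded above and below.

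Identify $V_j$ with $V[p^j]$. The image of $\Sel_Q$ in $H^1(G_\Q,V/V[p^j])$ lies in the kernel of the map to $H^1(G_\Q,V)$ induced by $p^j$. This kernel has order at most $|H^0(G_\Q,V_j)|$. A class of $\Sel_Q$ with zero image is represented by a cocycle with values in $V[p^j]$. Locally this cocycle lies in $Z_v[p^j]$, which equals $p^{m-j}Z_v$ because $Z_v$ is free. So the class comes from $\Sel(j)$, and $|\Sel_Q|\ll|\Sel(j)|$.

The inclusion $V_j^*\subset V^*$ maps $\Sel^*(j)$ into $\Sel_Q^*[p^j]$, with kernel of order at most $|H^0(G_\Q,V_{m-j}^*)|$. Altogether,
\[|\Sel_Q^*|\ll|\Sel_Q|\ll|\Sel(j)|\ll|\Sel^*(j)|\ll|\Sel_Q^*[p^j]|.\]
So $p^j\Sel_Q^*$ has bounded order, which proves the proposition.
\end{proof}

\subsection{Successive approximation}\label{limit}

\begin{proof}[Proof of Theorem \ref{lifting}]
Fix an even $m>2(C+c)$. Take the datum of Lemma \ref{gap} and the set $Q$ of Proposition \ref{Selmer}. Put $e=m/2+C$ and $k=e+c$, so that $k<m$.

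Let $S^+$ be the union of $S\cup Q$ and finitely many further primes, at which we use unramified lifts and the charts of Lemma \ref{explicit}(1). This does not change the dual Selmer group. By the Chebotarev density theorem, we can choose these primes so that $\ker^1(G_{\Q,S^+},V^*)\subset H^1(\Gal(K/\Q),V^*)$. Since $\Frob_{v_0}$ is central in $\Gal(K/\Q)$, Sah's lemma and (D1) show that $p^c$ kills $\ker^2(G_{\Q,S^+},V)$.

Suppose that $j\ge n+m$, and that $\rho^{(j)}:G_{\Q,S^+}\to\GL_2(\cO/p^j)$ is congruent to $\rho_1$ modulo $p^n$ and is, at each $v\in S^+$, the reduction of some $r_v^{(j)}\in\cD_v$. We start with $\rho^{(n+m)}=\rho_1$. By (O), $\rho^{(j)}\bmod p^{j-c}$ has a lift $\tilde\rho:G_{\Q,S^+}\to\GL_2(\cO/p^{j-c+m})$. Write
\[r_v^{(j)}\equiv(1+p^{j-c}z_v)\tilde\rho\pmod{p^{j-c+m}}.\]
As $p^e$ kills the dual Selmer group, (D2) gives $h\in Z^1(G_{\Q,S^+},V)$ with $h|_{G_v}=p^ez_v+l_v$ and $l_v\in Z_v$ for all $v\in S^+$. Put
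\[\rho^{(j-k+m)}=(1+p^{j-k}h)\tilde\rho\bmod p^{j-k+m}.\]
Its restriction to $G_v$ is $(1+p^{j-k}l_v)r_v^{(j)}$. Since $j-k\ge n$, Lemma \ref{linearize} shows that this is the reduction of a member of $\cD_v$. The new representation has level greater than $j$, and it is congruent to $\rho^{(j)}$ modulo $p^{j-k}$.

The resulting sequence converges to a representation $\rho':G_{\Q,S^+}\to\GL_2(\cO)$ congruent to $\rho_1$ modulo $p^n$. By compactness, $\rho'|_{G_v}\in\cD_v$ for every $v\in S^+$. This gives the assertions about inertial types and Hodge-Tate weights. Finally, $n>b$, so $\rho'(G_\Q')\cap\Gamma_b$ surjects onto $\Gamma_b/\Gamma_{b+1}$. Hence $\rho'(G_\Q')\supset\Gamma_b$, and $\rho'$ is absolutely irreducible.
\end{proof}

\section{The proof in the irreducible case}\label{sec irr}
In this section we prove Theorems \ref{main} and \ref{closure} for irreducible $\rho$, in a quantitative form. After conjugation, $\rho$ takes values in $\GL_2(\cO)$ for some $\cO$.

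\subsection{The proof}

\begin{lem}\label{scalar}
If $\rho:G_\Q\to\GL_2(\cO)$ is absolutely irreducible, there is $g\in G_\Q$ such that $\rho(g)$ is scalar and $\varepsilon(g)\ne1$.
\end{lem}
\begin{proof}
Otherwise $\varepsilon$ factors through the projective image $P$ of $\rho$. Its derivative is a non-zero $P$-invariant homomorphism $\Lie P\to\Q_p$ of Lie algebras over $\Q_p$. The $\Qb$-span of $\Lie P$ is a non-zero $P$-stable subalgebra of $\mathfrak{sl}_2(\Qb)$. By irreducibility, it is either all of $\mathfrak{sl}_2(\Qb)$, or a Cartan subalgebra on which some element of $P$ acts by $-1$. In the first case the radical of $\Lie P$ spans a solvable ideal, so $\Lie P$ is semisimple. In neither case can the homomorphism exist.
\end{proof}

\begin{thm}\label{irr}
Let $\rho:G_\Q\to\GL_2(\cO)$ be odd and absolutely irreducible. Let $g$ be as in Lemma \ref{scalar}, put $c=\val(\varepsilon(g)-1)$, and let $N\ge9c+3$. Suppose that $r:G_p\to\GL_2(\overline\Z_p)$ is de Rham with distinct Hodge-Tate weights and $r\equiv\rho|_{G_p}\pmod{p^N}$. Then there is a modular $\rho'$ with
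\[\rho'\equiv\rho\pmod{p^{N-1-5c}}.\]
It has the Hodge-Tate weights and inertial type of $r$ at $p$, and the inertial type of $\rho$ at every other prime. If $\det r=\det\rho|_{G_p}$, we may take $\det\rho'=\det\rho$.
\end{thm}
\begin{proof}
Enlarge $\cO$ so that $r$ is defined over it. By class field theory, there is a character $\theta$ of $\Gal(\Q(\mu_{p^\infty})/\Q)$ which agrees with $\det r/\det\rho$ on inertia at $p$. It is trivial modulo $p^N$, so $\delta=\theta\det\rho$ is odd. Since $N\ge3$, any character which is trivial modulo $p^N$ has a unique square root which is trivial modulo $p^{N-1}$.

Let $r_p$ be the twist of $r$ by the square root of the unramified character $\delta/\det r$. If $v=\infty$, or if $v\ne p$ is a prime where $\rho\bmod p^N$ ramifies, put $r_v=(\rho\otimes\theta^{1/2})|_{G_v}$. At any other prime, inertia acts on $\rho$ with eigenvalues which are roots of unity congruent to $1$ modulo $p^N$, hence equal to $1$. There $\rho$ has trivial inertial type and $\delta$ is unramified, and we take for $r_v$ an unramified lift of $\rho\bmod p^N$ with determinant $\delta$.

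Now apply Theorem \ref{lifting} to $\rho\bmod p^{N-1}$. The resulting lift is modular by Theorem \ref{FM}.
\end{proof}

Taking $r=\rho|_{G_p}$ and letting $N\to\infty$ proves Theorem \ref{main} for irreducible $\rho$. Letting $r$ tend to $\rho|_{G_p}$ proves the ``if'' part of Theorem \ref{closure} for irreducible $\rho$. The ``only if'' part holds for every $\rho$, since modular representations are odd and de Rham with distinct Hodge-Tate weights.

\section{The proof in the reducible case}\label{sec red}
In this section we treat sums of two characters. We first approximate a non-split extension, using Proposition \ref{step} to reach the situation of Theorem \ref{lifting}.

\subsection{Non-split extensions}
Let $\chi_1,\chi_2:G_\Q\to\cO^\times$ be de Rham characters such that $\chi_1/\chi_2$ is odd and equal to $\varepsilon^k$ times a character of finite order, with $k\ge1$. Let
\[\rho=\mat{\chi_1}*0{\chi_2}:G_\Q\to\GL_2(\cO)\]
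be finitely ramified and non-split over $E$. Such an extension exists. Indeed, $\chi_1/\chi_2$ is odd, so the global Euler characteristic formula gives $H^1(G_{\Q,S},E(\chi_1/\chi_2))\ne0$ for any large enough finite set $S$. Since $k\ge1$, we have $H^1_g=H^1$ for $\chi_1/\chi_2$ at $p$ \cite[Section 3]{BK90}, so $\rho$ is de Rham.

Let $\cG$ be the image of $(\rho,\varepsilon)$, and put $W=\Hom_{\Z_p}(\kg,\Z_p(1))$. Then $(\kg/p^m)^*=W/p^m$ and $W[1/p]\cong\kg[1/p](1)$.

\begin{lem}\label{e0}
There is $e_0\ge1$ such that, for every $m$, $p^{e_0}$ kills $H^1(\cG,W/p^m)$, and kills $\Hom_{G_\Q}(A,W/p^m)$ for every subquotient $A$ of the $\Z_p[G_\Q]$-module $\kg$.
\end{lem}
\begin{proof}
By Sah's lemma, the extension remains non-split over the field cut out by $\chi_1,\chi_2,\varepsilon$. So $\Lie\cG=\Q_pt\oplus\mathfrak u$, where $\mathfrak u$ is a non-zero $\Q_p$-subspace of $EY_+$ and $d\varepsilon(t)=1$. After a unipotent change of basis over $E$, we may assume that $t$ acts diagonally. It has weight $k$ on $\mathfrak u$. On $W[1/p]$ it has weights $k+1$, $1$, $1-k$, on the lines spanned by $Y_+$, $H=\diag(1,-1)$ and $Y_-$ respectively.

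The $\mathfrak u$-invariants of $W[1/p]$ form the line of weight $k+1\ne0$. Hence $H^0(\Lie\cG,W[1/p])=0$, and $H^1(\Lie\cG,W[1/p])$ embeds in the weight zero part of $H^1(\mathfrak u,W[1/p])$. The weights on $1$-cochains are $1$, $1-k$ and $1-2k$, so only $k=1$ needs attention. In that case a cocycle of weight zero has the form $xY_+\mapsto\beta(x)H$. The cocycle condition says that $x\beta(x')=x'\beta(x)$, so the cocycle is the coboundary of a multiple of $Y_-$. Thus $H^1(\Lie\cG,W[1/p])=0$, and Lemma \ref{Lazard} gives the first assertion.

Let $I$ be the annihilator of $\kg$ in $\Z_p[G_\Q]$. It is a two-sided ideal, so the vectors of $W[1/p]$ killed by $I$ form a subrepresentation. If this is non-zero, it meets the line of $\mathfrak u$-invariants. Choose $\gamma\in G_\Q$ such that $x=\varepsilon(\gamma)$ has infinite order and $(\chi_1/\chi_2)(\gamma)=x^k$. The element $(\gamma-x^k)(\gamma-1)(\gamma-x^{-k})$ lies in $I$. It acts invertibly on that line, where $\gamma$ acts by $x^{k+1}$. So no non-zero vector of $W$ is killed by $I$.

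Consequently, finitely many elements of $I$ define an injection $W\to W^{\oplus l}$, and the subgroup of $W/p^m$ killed by $I$ has bounded exponent. Every equivariant map $A\to W/p^m$ lands in this subgroup.
\end{proof}

\begin{prop}\label{Borel}
For every $n\ge32e_0$, there is a modular $\rho'$ with $\rho'\equiv\rho\pmod{p^{n-4e_0}}$ which has the determinant, Hodge-Tate weights and inertial types of $\rho$.
\end{prop}
\begin{proof}
Put $\delta=\det\rho$ and $m=28e_0$. Let $S_0$ consist of $p$, $\infty$ and the primes where $\rho$ ramifies, and put $r_v=\rho|_{G_v}$ for $v\in S_0$.

Choose a prime $v_0\notin S_0$ with $\rho(\Frob_{v_0})\equiv1\pmod{p^{n+1}}$, and put $c=\val(v_0-1)$. Let $r_{v_0}$ be the unramified scalar representation with determinant $\delta$ which is trivial modulo $p^n$. Let $K_1$ be the field cut out by $\rho$ and $\varepsilon$ modulo $2p^{n+9c+2m}$. Choose further distinct primes $v_Y$ ($Y\in\kB$) which split completely in $K_1$, and define unramified lifts by
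\[r_{v_Y}(\Frob_{v_Y})=(1+p^nY)\rho(\Frob_{v_Y}).\]
With $\rho\bmod p^n$, this is a datum of level $n$. By Lemma \ref{e0}, Proposition \ref{step} applies with $K_0=K_1$ and $e=e_0$. It gives a datum of level $n+24e_0$ which is congruent to $\rho$ modulo $p^{n-4e_0}$.

Suppose that we have reached a datum of level $N$, where $n+24e_0\le N<n+9c$, and that its representation $\rho_N$ is congruent to $\rho$ modulo $p^{n-4e_0}$. Since $n-4e_0\ge m$, the module $V=\kg/p^m$ is unchanged, so (b) of Proposition \ref{step} holds with $e=e_0$. Let $K_0$ be the extension of $K_1$ cut out by $\rho_N$, and identify $D=\Gal(K_0/K_1)$ with its image under $\rho_N$. The elements $\Frob_{v_Y}$ show that
\[\Gamma_n/\Gamma_N\subset D\subset\Gamma_{n-4e_0}/\Gamma_N.\]
Consider an equivariant homomorphism $D\to V^*$. Its restriction to $\Gamma_n$ factors through $\Gamma_n/\Gamma_{n+m}\cong V$, so that restriction is killed by $p^{e_0}$. The $p^{4e_0}$-th power of any element of $D$ lies in $\Gamma_n/\Gamma_N$, so the homomorphism itself is killed by $p^{5e_0}$. By inflation-restriction and Lemma \ref{e0}, condition (a) holds with $e=6e_0$. Proposition \ref{step} now raises the level by $m-24e_0>0$, and it preserves the reduction modulo $p^n$ because $N-24e_0\geq n$.

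After finitely many steps we reach a level $N\ge n+9c$, and $\rho_N(\Frob_{v_0})$ is scalar. Apply Theorem \ref{lifting} with $g=\Frob_{v_0}$, using unramified lifts at the primes outside the datum. Since $N-5c\ge n$, the lift is congruent to $\rho$ modulo $p^{n-4e_0}$. It is modular by Theorem \ref{FM}.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{main} for reducible $\rho$]
Write $\rho=\chi_1\oplus\chi_2$. Each $\chi_i$ is de Rham, so it is a power of $\varepsilon$ times a character of finite order. After reordering, we are in the situation of the previous subsection. Multiplying the upper right entry of a non-split extension by $p^j$ gives a sequence of non-split extensions which converges to $\rho$. They all have the determinant, weights and inertial types of $\rho$, and Proposition \ref{Borel} applies to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure} for reducible $\rho$]
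Suppose that $\rho=\chi_1\oplus\chi_2$ is odd and that $\rho|_{G_p}$ is a limit of de Rham representations. The coefficients of the Sen polynomial are analytic functions on the generic fibre of the local framed deformation ring \cite{Sen88}. Hence the Sen weights of $\rho|_{G_p}$ are limits of integers. It follows that
\[\chi_i=\eta_i\langle\varepsilon\rangle^{a_i},\]
where $\eta_i$ has finite order, $a_i\in\Z_p$, and $\langle\varepsilon\rangle$ is the projection of $\varepsilon$ to $1+2p\Z_p$. Approximating $a_1,a_2$ by distinct integers expresses $\rho$ as a limit of odd representations which are de Rham with distinct Hodge-Tate weights. Each of these is a limit of modular representations by Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{NSW08}

\bibitem[BG19]{BG19} R. Bellovin and T. Gee. $G$-valued local deformation rings and global lifts. \textit{Algebra \& Number Theory}, 13, 2019.

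\bibitem[BK90]{BK90} S. Bloch and K. Kato. $L$-functions and Tamagawa numbers of motives. In \textit{The Grothendieck Festschrift, Vol. I}. Birkh\"auser, 1990.

\bibitem[Cal12]{Cal12} F. Calegari. Even Galois representations and the Fontaine-Mazur conjecture II. \textit{J. Amer. Math. Soc.}, 25, 2012.

\bibitem[CP18]{CP18} M. Camporino and A. Pacetti. Congruences between modular forms modulo prime powers. \textit{Rev. Mat. Iberoam.}, 34, 2018.

\bibitem[DT26]{DT26} A. Dotto and J. A. Thorne. On the modularity of residually reducible Galois representations of rank 2. arXiv:2610.41764, 2026.

\bibitem[FKP21]{FKP21} N. Fakhruddin, C. Khare, and S. Patrikis. Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations. \textit{Duke Math. J.}, 170, 2021.

\bibitem[FKP22]{FKP22} N. Fakhruddin, C. Khare, and S. Patrikis. Lifting and automorphy of reducible mod $p$ Galois representations over global fields. \textit{Invent. Math.}, 228, 2022.

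\bibitem[HR08]{HR08} S. Hamblen and R. Ramakrishna. Deformations of certain reducible Galois representations, II. \textit{Amer. J. Math.}, 130, 2008.

\bibitem[Kha03]{Kha03} C. Khare. Limits of residually irreducible $p$-adic Galois representations. \textit{Proc. Amer. Math. Soc.}, 131, 2003.

\bibitem[Kis08]{Kis08} M. Kisin. Potentially semi-stable deformation rings. \textit{J. Amer. Math. Soc.}, 21, 2008.

\bibitem[KLR05]{KLR05} C. Khare, M. Larsen, and R. Ramakrishna. Constructing semisimple $p$-adic Galois representations with prescribed properties. \textit{Amer. J. Math.}, 127, 2005.

\bibitem[KR03]{KR03} C. Khare and R. Ramakrishna. Finiteness of Selmer groups and deformation rings. \textit{Invent. Math.}, 154, 2003.

\bibitem[KR15]{KR15} C. Khare and R. Ramakrishna. Lifting torsion Galois representations. \textit{Forum Math. Sigma}, 3, 2015.

\bibitem[Laz65]{Laz65} M. Lazard. Groupes analytiques $p$-adiques. \textit{Publ. Math. Inst. Hautes \'Etudes Sci.}, 26, 1965.

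\bibitem[NSW08]{NSW08} J. Neukirch, A. Schmidt, and K. Wingberg. \textit{Cohomology of Number Fields}. Springer, second edition, 2008.

\bibitem[OAI26]{OAI26} OpenAI. Fontaine-Mazur modularity at the prime 2. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[Pan22]{Pan22} L. Pan. The Fontaine-Mazur conjecture in the residually reducible case. \textit{J. Amer. Math. Soc.}, 35, 2022.

\bibitem[Ram00]{Ram00} R. Ramakrishna. Infinitely ramified Galois representations. \textit{Ann. of Math.}, 151, 2000.

\bibitem[Ram02]{Ram02} R. Ramakrishna. Deforming Galois representations and the conjectures of Serre and Fontaine-Mazur. \textit{Ann. of Math.}, 156, 2002.

\bibitem[Sen88]{Sen88} S. Sen. The analytic variation of $p$-adic Hodge structure. \textit{Ann. of Math.}, 127, 1988.

\bibitem[Tho26]{Tho26} J. A. Thorne. Towards the Fontaine-Mazur conjecture for $\GL_2$. arXiv:2608.07186, 2026.

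\bibitem[Zha24]{Zha24} X. Zhang. On the Fontaine-Mazur conjecture for $p=3$. arXiv preprint, 2024.

\end{thebibliography}
\end{document}
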